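\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Controllability on bounded domains]{Random beams and exact controllability of the energy-critical Schr\"odinger equation on bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet problem for $i\partial_tu+\Delta u=\pm|u|^{p-1}u+g$, $3<p\leq5$, on a compact three-manifold with boundary. The force $g$ is confined to a set satisfying the geometric control condition. We show that such a force can multiply the solution by any smooth phase, approximately and in arbitrarily short time. From this we deduce that any two states of $H^1_0$ can be joined exactly, in any positive time, by a force in $L^2_tH^{1/2}_x$. The result covers the energy-critical equation of either sign on bounded domains of $\R^3$, where the unforced Cauchy problem is not known to be well posed in $H^1_0$.
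\end{abstract}

\maketitle

\section{Introduction}

Our subject is the forced nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=F(u)+g,\qquad u|_{\partial M}=0,\qquad F(u)=\mu|u|^{p-1}u,
\end{equation}
where $\mu=\pm1$ and $3<p\leq5$ throughout. Here $M$ is a smooth compact connected Riemannian three-manifold with possibly empty boundary, for instance the closure of a smooth bounded domain in $\R^3$. The force $g$ must vanish outside a given relatively open set $\omega\subset M$.

Let $\Delta$ be the Dirichlet Laplacian, $\Lambda=\sqrt{1-\Delta}$, and $\cH^s=D(\Lambda^s)$, with dual $\cH^{-s}$. Thus $\cH^s=H^s\cap H^1_0$ for $1\leq s\leq2$. Put
$$
X_T=C([0,T];\cH^1)\cap L^4([0,T];L^\infty(M)).
$$
A \emph{controlled trajectory} is a solution $u\in X_T$ of \eqref{NLS} for some $g\in L^2([0,T];\cH^{1/2})$ vanishing outside $\omega$. By Gronwall's inequality in $L^2$, it is determined by $u(0)$ and $g$. We write
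$$
u_0\to_Tu_1
$$
if for every $\eps>0$ some controlled trajectory of duration less than $T+\eps$ starts at $u_0$ and ends within $\eps$ of $u_1$ in $\cH^1$.

When a Schr\"odinger equation is controlled through a potential, the basic operation is multiplication of the state by a phase. This was developed by Duca and Nersesyan \cite{DN} and by Beauchard and Pozzoli \cite{BP}; see also \cite{BCP,CXZ}. In \eqref{NLS} there is no potential to choose, and nothing acts outside $\omega$. Our first result says that all phases are nevertheless available.

\begin{theorem}\label{phases}
Suppose that $\omega$ satisfies the geometric control condition stated below. Then $u\to_0e^{iV}u$ for every $u\in\cH^2$ and every real $V\in C^\infty(M)$.
\end{theorem}

The hypothesis is that of Bardos, Lebeau and Rauch \cite{BLR}:
\begin{itemize}
\item[(GCC)] Geodesics have no contact of infinite order with $\partial M$, and there is $T_0$ such that every generalized geodesic of length $T_0$ meets $\omega$.
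\end{itemize}

The proof is in the spirit of Coron's return method \cite{Co}. We emit from $\omega$ a large wave of frequency $1/h$, which crosses $M$ in time $O(h)$ and acts on the rest of the solution through an averaged potential. Reflected waves form caustics, so we take the wave to be Gaussian; random waves have bounded $L^q$ norms in any geometry (cf.\ \cite{BL}). The averaged potential is a strictly convex function of the variance. A ripple in the variance that survives only near one point therefore produces a potential localized near that point.

\subsection{Exact controllability}
We apply Theorem \ref{phases} to the problem of joining two given states exactly. For the linear equation, Lebeau \cite{Le} proved that geometric control gives exact controllability in every positive time. Perturbative arguments extend linear results to small data or to neighborhoods of regular solutions; see \cite{RZ} and the survey \cite{La2}.

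For large data, Dehman, G\'erard and Lebeau \cite{DGL} treated defocusing equations on closed surfaces. Laurent \cite{La1} treated the defocusing cubic equation on closed three-manifolds with sufficiently good bilinear Strichartz estimates, such as tori and $S^3$. Both works assume a unique continuation property, which Loyola \cite{Lo} later removed on surfaces and on these model manifolds. In these results the control time depends on the size of the data, and \cite{La1} asks whether there really is a minimal time. Small-time global controllability has recently been obtained for the cubic equation on the torus, by the return method and transport induced by phases \cite{Tor}. Lipschitz and logarithmic nonlinearities are treated in \cite{ZL}. For the energy-critical power $p=5$, the results known to us are for small data, on $\R^3$ \cite{BCCD} and in exterior domains \cite{CRZ}.

On a bounded domain there is an additional obstacle, since the energy space has no Cauchy theory to build on. Strichartz estimates lose derivatives on compact manifolds \cite{BGT,BSS}. Planchon \cite{Pl} reaches $H^s$, $s>1$, for the cubic equation, but for $p>3$ local well-posedness in $H^1_0$ on general domains is, to our knowledge, open even for small data. Controllability holds all the same.

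\begin{theorem}\label{main}
Let $3<p\leq5$ and $\mu=\pm1$, and suppose that $\omega$ satisfies {\rm(GCC)}. For every $T>0$ and all $u_0,u_1\in H^1_0(M)$ there is $g\in L^2([0,T];\cH^{1/2})$, vanishing outside $\omega$, such that \eqref{NLS} has a unique solution $u\in X_T$ with $u(0)=u_0$, and this solution satisfies $u(T)=u_1$.
\end{theorem}

There is no restriction on the size of the data, the sign of the nonlinearity or the time. We use neither a conservation law nor nonlinear unique continuation. The force is half a derivative rougher than the state, whereas in \cite{DGL,La1,Lo} it takes values in $H^1$. This is because it contains a first-order damping term, which absorbs each frequency as it enters $\omega$ and restores the scale-invariant Strichartz estimate.

Section \ref{sec phases} contains the estimates for the damped flow, the construction of the random waves, and the proof of Theorem \ref{phases}. Theorem \ref{main} is proved in Section \ref{sec control}. Section \ref{sec further} discusses boundary control and the limits of the method. We write $\|\cdot\|$ and $\|\cdot\|_s$ for the norms of $L^2$ and $\cH^s$, $M^\circ$ for the interior of $M$, and $d(x)=\min(1,\operatorname{dist}(x,\partial M))$. Hardy's inequality reads $\|u/d\|\lesssim\|u\|_1$. Smooth functions act boundedly on $\cH^s$ for $|s|\leq2$. Since $p>3$, the function $F$ is $C^3$, and the map $F:\cH^2\to\cH^2$ has Lipschitz constant $O(r^{p-1})$ on the ball of radius $r$.

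\section{Proof of Theorem \ref{phases}}\label{sec phases}

By (GCC), compactness and \cite{BLR}, there is a real $a\in C_c^\infty(\omega)$, which need not vanish on $\partial M$, through which the wave equation is observable. We use two standard consequences (see \cite{Mi}):
\begin{align}
\lambda\|u\|&\lesssim\|(\Delta+\lambda^2)u\|+\lambda\|au\|,&& u\in\cH^2,\ \lambda\geq1,\label{hautus}\\
\|\phi\|^2&\lesssim_T\int_0^T\|ae^{it\Delta}\phi\|^2dt,&&\phi\in L^2,\ T>0.\label{obs}
\end{align}

\subsection{The damped flow}
Let $L=i\Delta-a\Lambda a$, with domain $\cH^2$. This operator is maximal dissipative, and its adjoint is its complex conjugate. Note that
\begin{equation}\label{feedback}
\partial_tz=Lz-if\quad\Longleftrightarrow\quad(i\partial_t+\Delta)z=f-ia\Lambda az.
\end{equation}
The last term is an admissible force when $z\in L^2\cH^{3/2}$. The smoothing effect of this damping is due to Aloui \cite{Al}. The passage from smoothing to Strichartz estimates follows \cite{ST,BSS}.

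\begin{lemma}\label{linear}
Let $T\leq1$, let $\partial_tu=Lu+f$ on $[0,T]$, and put $D_s=\|u(0)\|_s+\|f\|_{L^1\cH^s+L^2\cH^{s-1/2}}$. Then
\begin{align}
\|u\|_{L^\infty\cH^s}+\|u\|_{L^2\cH^{s+1/2}}&\lesssim D_s,\qquad0\leq s\leq\tfrac32,\label{kato}\\
\|u\|_{X_T}&\lesssim D_1.\label{strich}
\end{align}
Moreover, for $j=1,2$ and $t,h\in(0,1]$,
\begin{equation}\label{parab}
\|e^{tL}\phi\|_j\lesssim(h+t)^{-j}\left(\|\phi\|+h^j\|\phi\|_j\right).
\end{equation}
\end{lemma}

\begin{proof}
We claim that $(1+i\tau-L)u=f$, with $\tau\in\R$, implies $\|u\|\lesssim\langle\tau\rangle^{-1/2}\|f\|$. Otherwise there is a sequence with $\|u\|=1$, $\lambda=|\tau|^{1/2}\to\infty$ and $\|f\|=o(\lambda)$. Pairing with $u$ gives $\|au\|_{1/2}^2=o(\lambda)$, and the equation gives $\|u\|_2=O(\lambda^2)$. By interpolation $\|au\|_1=o(\lambda)$, so $\|(\Delta-\tau)u\|=o(\lambda)$. This forces $\tau=-\lambda^2$. Pairing $(\Delta+\lambda^2)u$ with $a^2u$ now gives
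$$
\lambda^2\|au\|^2\leq\|\nabla(au)\|^2+o(\lambda)=o(\lambda^2),
$$
which contradicts \eqref{hautus}.

The claim and the equation give $\|u\|_2\lesssim\langle\tau\rangle^{1/2}\|f\|$, hence $\|u\|_1\lesssim\|f\|$. The same holds for $L^*$. By duality and interpolation the resolvent is uniformly bounded from $\cH^{-1/2}$ to $\cH^{1/2}$. By Plancherel's theorem the Duhamel operator maps $L^2\cH^{-1/2}$ to $L^2\cH^{1/2}$, and then to $L^\infty L^2$ by the energy inequality. The dual of this last bound for $L^*$ is the homogeneous estimate for $L$. With Minkowski's inequality this proves \eqref{kato} for $s=0$.

The fractional domains of a maximal accretive operator are the complex interpolation spaces \cite{Ka}. Applying this to $1-L$ and its adjoint, we see that $(1-L)^{s/2}:\cH^{r+s}\to\cH^r$ is an isomorphism whenever $r,r+s\in[-2,2]$. It commutes with $L$. This gives \eqref{kato} in general and shows that $e^{tL}$ is bounded on $\cH^s$ for $0\leq s\leq2$. Consequently $\|e^{tL}\phi\|_{s+1/2}\lesssim t^{-1/2}\|\phi\|_s$ for $0\leq s\leq3/2$, and \eqref{parab} follows by iteration.

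For \eqref{strich}, extend $f$ by zero so that $T=1$, and let $u_\lambda=\mathbf 1_{[\lambda,2\lambda)}(\Lambda)u$ for dyadic $\lambda$. The semiclassical estimate of Blair, Smith and Sogge \cite{BSS} states that
$$
\|e^{it\Delta}\phi_\lambda\|_{L^q(I;L^r)}\lesssim\lambda^{\frac32-\frac3r-\frac2q}\|\phi_\lambda\|,\qquad|I|=\lambda^{-1},\quad\tfrac1q+\tfrac1r<\tfrac12,\quad r<\infty.
$$
Take $(q,r)=(3,12)$. By Bernstein's inequality and Duhamel's formula,
$$
\|u_\lambda\|_{L^3(I;L^\infty)}\lesssim\lambda^{5/6}\left(\lambda^{1/2}\|u_\lambda\|_{L^2(I;L^2)}+\|(f-a\Lambda au)_\lambda\|_{L^1(I;L^2)}\right).
$$
Square summing in $I$ and $\lambda$ and using \eqref{kato}, we get $\sum_\lambda\lambda^{1/3}\|u_\lambda\|_{L^3L^\infty}^2\lesssim D_1^2$. At each time we also have $\|u_\lambda\|_{L^\infty}\lesssim\lambda^{1/2}\|u\|_1$, and therefore
$$
\|u\|_{L^\infty}^4\lesssim\|u\|_1\,\sup_\lambda\left(\lambda^{1/6}\|u_\lambda\|_{L^\infty}\right)^3.
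$$
Integration in time gives \eqref{strich}.
\end{proof}

\begin{lemma}\label{nonlinear}
{\rm(i)} Let $U$ be a controlled trajectory on $[0,T]$. For small $z_0\in\cH^1$ there is a controlled trajectory starting at $U(0)+z_0$ which differs from $U$ by $O_U(\|z_0\|_1)$ in $X_T$.

{\rm(ii)} For every $u_0\in\cH^1$ and $T>0$, there is a controlled trajectory $u$ starting at $u_0$ with $u(t)\in\cH^2$ for some $t\leq T$. If $\|u_0\|_1$ is small, one can arrange that $\|u(t)\|_2\lesssim_T\|u_0\|_1$.
\end{lemma}

\begin{proof}
For $T\leq1$ the chain rule and the assumption $p\leq5$ give
\begin{equation}\label{lip}
\begin{split}
\|F(u)-F(v)\|_{L^1\cH^1}\lesssim{}&\left(\|u\|_{L^4L^\infty}+\|v\|_{L^4L^\infty}\right)^{p-2}\\
&\times\left(\|u\|_{X_T}+\|v\|_{X_T}\right)\|u-v\|_{X_T}.
\end{split}
\end{equation}
For (i), cut $[0,T]$ into finitely many intervals on which $\|U\|_{L^4L^\infty}$ is small in terms of $\|U\|_{X_T}$. On each of them solve $\partial_tz=Lz-i[F(U+z)-F(U)]$ by contraction, using \eqref{strich} and \eqref{lip}. By \eqref{feedback} and \eqref{kato}, $U+z$ is a controlled trajectory.

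For (ii), let $\eta$ be small in terms of $\|u_0\|_1$, and choose an interval on which $\|e^{tL}u_0\|_{L^4L^\infty}\leq\eta$. For small data any interval of length at most $1$ will do. Solve $\partial_tu=Lu-iF(u)$ by contraction in the ball of radius $\eta$ about $e^{tL}u_0$ in $X_T$. Then $u\in L^2\cH^{3/2}$, so we may restart from a state in $\cH^{3/2}$. Moser's estimate $\|F(u)\|_{3/2}\lesssim\|u\|_{L^\infty}^{p-1}\|u\|_{3/2}$ and \eqref{kato} bound the new Picard iterates in $L^\infty\cH^{3/2}\cap L^2\cH^2$. Chebyshev's inequality in time, used at both steps, gives the conclusion.
\end{proof}

By (i), the relations $u_0\to_Tu_1$ and $u_1\to_{T'}u_2$ imply $u_0\to_{T+T'}u_2$. Also, if $u_0\to_{T_n}u_n$, where $T_n$ tends to $T$ and $u_n$ tends to $u$ in $\cH^1$, then $u_0\to_Tu$. We use both facts without comment.

\subsection{Reflected beams}
Let $\Phi_s$ be the Hamiltonian flow of $|\xi|^2$ with specular reflection at $\partial M$. Call a nonzero covector $(x_0,\xi_0)$ over $M^\circ$ \emph{good} if there is an interval $J=[s_-,s_+]$, with $s_-<0<s_+$, having two properties. On $J$ the trajectory reflects finitely many times, always transversally. At both endpoints it lies over $\omega\cap M^\circ$.

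Almost every billiard trajectory exists for all time and has only isolated, transversal reflections (see \cite{ZZ}). By (GCC) such a trajectory is good. Hence the base points of good covectors form an open set $M_0\subset M^\circ$ of full measure.

Fix a good covector and a small neighborhood $\cO$ of it. Choose a real $\chi\in C_c^\infty((s_-,s_+))$ equal to $1$ except near $s_\pm$. Choose $\tilde a\in C_c^\infty(\omega\cap M^\circ)$ equal to $1$ near the projection of $\Phi_s(\overline\cO)$ for all $s\in J\cap\supp(1-\chi)$. For $b\in C_c^\infty(\cO)$ and $s\in J$ set
$$
\rho_b(s,x)=(2\pi)^{-3}\int_{T_x^*M}b\circ\Phi_{-s}(x,\xi)\,d\xi,
$$
where the integrand is zero off $\Phi_s(\cO)$. We use the semiclassical calculus of \cite{Zw}. An operator is $O(h^\infty)$ if its kernel is $O(h^\infty)$ in $C^\infty$.

\begin{lemma}\label{beam}
Let $B$ be a semiclassical pseudodifferential operator of order zero with principal symbol $b$, with kernel supported in $M^\circ\times M^\circ$, and microsupported in $\cO$. Put $B(s)=e^{ihs\Delta}Be^{-ihs\Delta}$. Then $\rho_b\in C^\infty(J\times M)$ and, uniformly for $s\in J$,
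\begin{equation}\label{diag}
\left|h^3B(s)(x,x)-\rho_b(s,x)\right|\lesssim\frac h{d(x)},\qquad(1-\tilde a)\chi'(s)B(s)=O(h^\infty).
\end{equation}
\end{lemma}

\begin{proof}
Embed $M$ in a closed manifold $\tilde M$. Let $\Phi_s^j$ be the flow along the $j$th leg of the broken trajectories, continued in $\tilde M$ for a short time past the adjacent reflections. We use the geometric optics parametrix for transversal reflection. If $Q$ is microsupported near $(x_0,\xi_0)$, then on $M$
$$
e^{ihs\Delta}Q=\sum_jS_j(s)Q+O(h^\infty),\qquad s\in J.
$$
Here $S_j(s)$ is a Fourier integral operator of order zero on $\tilde M$ associated with the graph of $\Phi_s^j$. Its principal symbol has modulus one over $M$, and it vanishes unless $s$ is close to the time interval of the $j$th leg. This construction is given for the wave equation in \cite{Ch,GM}. It applies without change to $hD_s-h^2\Delta$, whose symbol also has two simple real roots in the normal frequency at a transversal point.

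Thus $B(s)=\sum_{j,k}S_jBS_k^*+O(h^\infty)$. By Egorov's theorem $S_jBS_j^*$ is pseudodifferential, with principal symbol $b\circ(\Phi_s^j)^{-1}$ over $M$. On the diagonal these terms add up to $h^{-3}(\rho_b+O(h))$, which also shows that $\rho_b$ is smooth up to the boundary. On $\supp\chi'$ only one term is present, and the second assertion in \eqref{diag} follows.

It remains to treat $S=S_{j+1}BS_j^*$, and the term with the indices exchanged, for $s$ near a reflection time. The operator $S$ is associated with $\kappa=\Phi_s^{j+1}\circ(\Phi_s^j)^{-1}$. Let $y$ be the signed distance to $\partial M$, and let $s_*$ be the reflection time, a smooth function on $\cO$. By transversality, $y\circ\Phi_s^j$ and $y\circ\Phi_s^{j+1}$ are equal to $s-s_*$ times smooth nonvanishing functions of opposite signs. Hence $y\circ\kappa=-cy$ for a smooth $c>0$.

Let $C$ quantize $c$, and write $S=S'(1+C)+O(h)$, with $S'$ a Fourier integral operator of the same type. Egorov's theorem gives $yS'+S'Cy=O(h)$, that is,
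$$
Sy+[y,S']=O(h).
$$
These errors are compactly microlocalized and have $L^2$ operator norm $O(h)$, so their kernels are $O(h^{-2})$. The kernel of $[y,S']$ vanishes on the diagonal. Therefore $|y(x)S(x,x)|\lesssim h^{-2}$, as required. The other term is handled by taking adjoints.
\end{proof}

Now let $b\in C_c^\infty(\cO)$ be real and let $B$ quantize it. Put $b_0=(8\pi)^{3/4}e^{-|\xi|^2}$, so that $(2\pi)^{-3}\int b_0^2\,d\xi=1$. For $s\in J$ define
\begin{equation}\label{Ksigma}
K(s)=(8\pi)^{3/4}e^{h^2\Delta}+\chi(s)B(s),\qquad\sigma=1+2\chi\rho_{b_0b}+\chi^2\rho_{b^2}.
\end{equation}
Extend $K$, $\chi'B$ and $\sigma$ periodically in $s$ with period $|J|$, and write $\langle\cdot\rangle$ for the mean over a period. The function $\sigma$ is smooth. It is bounded below by a positive constant, since $\sigma=(2\pi)^{-3}\int(b_0+\chi\,b\circ\Phi_{-s})^2d\xi$.

The Dirichlet heat kernel equals $(4\pi t)^{-3/2}(1+O(t+e^{-cd(x)^2/t}))$ on the diagonal. When one variable stays in a compact subset of $M^\circ$, it agrees to infinite order in $t$ with the heat kernel of $\tilde M$. Thus Lemma \ref{beam} applies, up to $O(h^\infty)$, to $Be^{h^2\Delta}$, to its adjoint and to $BB^*$. We obtain
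\begin{equation}\label{variance}
\left|h^3(KK^*)(s)(x,x)-\sigma(s,x)\right|\lesssim\frac h{d(x)},\qquad\|K(s)\|_{L^2\to\cH^k}\lesssim_kh^{-k}\quad(k\geq0).
\end{equation}

\subsection{Averaging}
Let $Z$ be a standard complex Gaussian variable, and for $\nu\geq0$ put
$$
\mathcal F(\nu,v)=\E F(v+\nu Z).
$$
This is a $C^3$ function with $\mathcal F(\nu,0)=0$. Its derivative with respect to the variance $\nu^2$ is $\E(\partial\bar\partial F)(v+\nu Z)$, and $\partial\bar\partial F$ is odd and locally Lipschitz. Hence, for bounded arguments,
\begin{equation}\label{varlip}
|\mathcal F(\nu_1,v)-\mathcal F(\nu_2,v)|\lesssim|\nu_1^2-\nu_2^2|\,|v|.
\end{equation}

\begin{proposition}\label{averaging}
Let $T\leq1$ and $0\leq\alpha\in C_c^\infty((0,T))$, and let $\sigma$ be as in \eqref{Ksigma}. If $v\in C([0,T];\cH^2)$ solves
\begin{equation}\label{averaged}
(i\partial_t+\Delta)v=\left\langle\mathcal F\big(\alpha(t)\sqrt\sigma,v\big)\right\rangle,
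\end{equation}
then $v(0)\to_Tv(T)$.
\end{proposition}

\begin{proof}
Constants may depend on $v$, $\alpha$ and $b$, but not on $h$. For a random variable $Y$ we write $Y\prec A$ if $\|Y\|_{L^q(\mathbb P)}\lesssim_{q,\eps}h^{-\eps}A$ for all $q<\infty$ and $\eps>0$, uniformly in $t$ and $x$.

\emph{Step 1: the random wave.} Let $\zeta=\sum_j\zeta_je_j$, where the $e_j$ form an orthonormal eigenbasis and the $\zeta_j$ are independent copies of $Z$. Almost surely $\zeta\in\cH^{-2}$. Set
$$
W(t)=\alpha(t)h^{3/2}K(t/h)e^{it\Delta}\zeta.
$$
By \eqref{variance}, $W(t,x)$ is a centered circular Gaussian variable with variance $\alpha(t)^2\sigma(t/h,x)+O(h/d(x))$. By the second bound in \eqref{variance} and Sobolev embedding, $h^j\nabla^jW(t,x)$ has bounded variance for each $j$. Taking high moments, integrating in $x$ and using Sobolev embedding again, we get
\begin{equation}\label{Wbounds}
\E\|W(t)\|_{L^q}^q\lesssim_q1,\qquad h^j\|\nabla^jW(t)\|_{L^\infty}\prec1.
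\end{equation}
On each period $B(t/h)e^{it\Delta}\zeta$ solves the free equation. Hence $(i\partial_t+\Delta)W=g_0+f_0$, where
\begin{align*}
g_0&=i\alpha h^{1/2}\,\tilde a\,(\chi'B)(t/h)e^{it\Delta}\zeta,\\
f_0&=i\alpha'h^{3/2}K(t/h)e^{it\Delta}\zeta+i\alpha h^{1/2}(1-\tilde a)(\chi'B)(t/h)e^{it\Delta}\zeta.
\end{align*}
The force $g_0$ is admissible. By \eqref{diag}, the operator in the last term of $f_0$ is $O(h^\infty)$.

\emph{Step 2: the mean of the nonlinearity.} Let
$$
P(s,t)=\int_0^s\Big(\mathcal F\big(\alpha(t)\sqrt{\sigma(s')},v(t)\big)-\big\langle\mathcal F\big(\alpha(t)\sqrt\sigma,v(t)\big)\big\rangle\Big)ds'.
$$
This is periodic in $s$, bounded in $\cH^2$, and zero when $\alpha(t)=0$. Since $v\in C^1L^2$, the derivative $\partial_tP$ is bounded in $L^2$. Put
$$
r(t)=-ihe^{h^2\Delta}P(t/h,t),\qquad U=v+r+W.
$$
Then $\|r\|_2\lesssim h$, and
$$
(i\partial_t+\Delta)(v+r)=\mathcal F\big(\alpha(t)\sqrt{\sigma(t/h)},v\big)+O_{L^2}(h).
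$$
Define the deterministic error $e=\E F(U)-(i\partial_t+\Delta)(v+r)$. By Step 1, \eqref{varlip} and Hardy's inequality,
$$
\|e(t)\|\lesssim h+h\|v/d\|\lesssim h.
$$
By \eqref{Wbounds} and the smoothing factor in $r$, we also have $\|e(t)\|_2\prec h^{-2}$. Interpolation gives
\begin{equation}\label{ebounds}
\|e(t)\|\lesssim h,\qquad\|e(t)\|_{1/2}\prec h^{1/4}.
\end{equation}
With $f=F(U)-\E F(U)-f_0$, we have
$$
(i\partial_t+\Delta)U=F(U)+g_0-f-e.
$$

\emph{Step 3: the fluctuation.} The field $f$ has mean zero and satisfies $\|f\|+h^2\|f\|_2\prec1$. It is not small, but its effect is. Let
$$
R(t)=-i\int_0^te^{(t-t')L}f(t')\,dt'.
$$
We claim that
\begin{equation}\label{Rbounds}
\|R(t)\|_{L^\infty}\prec h,\qquad\|R\|_{L^\infty\cH^1}\prec1,\qquad\|R(T)\|_1\prec h.
\end{equation}

Write $D_\eta$ for the derivative with respect to $\zeta$ in the direction $\eta\in L^2$. The Gaussian Poincar\'e inequality \cite{Pi} states that, for a $C^1$ function $Y$ of $\zeta$ of polynomial growth and $2\leq q<\infty$,
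\begin{equation}\label{poincare}
\|Y-\E Y\|_{L^q(\mathbb P)}\lesssim_q\Big\|\sup_{\|\eta\|=1}|D_\eta Y|\Big\|_{L^q(\mathbb P)}.
\end{equation}
For $\|\eta\|=1$ the function $\phi=D_\eta W$ satisfies $\|\phi\|_k\lesssim h^{3/2-k}$. In particular $\|\phi\|_{L^\infty}\lesssim1$ and $\|\nabla\phi\|_{L^4}\lesssim h^{-1/4}$. We have $D_\eta F(U)=F'(U)\phi$, which vanishes on $\partial M$. Differentiate this product twice. Estimate the derivatives of $W$ by \eqref{Wbounds}, and put $\nabla(v+r)$ in $L^4$ and $\nabla^2(v+r)$ in $L^2$. The term $D_\eta f_0$ obeys the same $L^2$ and $\cH^2$ bounds as $\phi$. The result is
$$
\sup_{\|\eta\|=1}\left(\|D_\eta f\|+h^2\|D_\eta f\|_2\right)\prec h^{3/2}.
$$
Now use Agmon's inequality $\|\psi\|_{L^\infty}\lesssim\|\psi\|^{1/4}\|\psi\|_2^{3/4}$, then \eqref{parab}, then \eqref{poincare}. For each $x$ we obtain
$$
\big|(e^{(t-t')L}f(t'))(x)\big|\prec h^{3/2}(h+t-t')^{-3/2}.
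$$
Integrating in $t'$ gives $|R(t,x)|\prec h$, and so $\|R(t)\|_{L^q}\prec h$ for every finite $q$. Interpolation with $\|R(t)\|_2\prec h^{-2}$, with $q$ large, gives the first bound in \eqref{Rbounds}.

By \eqref{parab} and H\"older's inequality,
$$
\|R(t)\|_1\lesssim\int_0^t\frac{\|f(t')\|+h\|f(t')\|_1}{h+t-t'}\,dt'\lesssim_qh^{-1/q}\big\|\,\|f\|+h\|f\|_1\big\|_{L^q_t},
$$
which gives the second bound. The third follows from the first and \eqref{parab}, because $f$ vanishes on a fixed interval ending at $T$.

Set $\tilde U=U+R$ and $\tilde e=e+F(\tilde U)-F(U)$. By \eqref{feedback},
\begin{equation}\label{approx}
(i\partial_t+\Delta)\tilde U=F(\tilde U)+g_0-ia\Lambda aR-\tilde e.
\end{equation}
By \eqref{Wbounds} and \eqref{Rbounds}, the difference $F(\tilde U)-F(U)$ is $\prec h$ in $L^2$ and $\prec1$ in $\cH^1$. Let
$$
m(t)=1+\|\tilde U(t)\|_{L^\infty}+h\|\nabla W(t)\|_{L^\infty},\qquad\eps=\tfrac1{100}.
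$$
By Markov's inequality there is $C_0$ such that, for all small $h$, some realization of $\zeta$ satisfies
\begin{equation}\label{good}
\begin{gathered}
\|\tilde U\|_{L^{24}_{t,x}}\leq C_0,\qquad\|m\|_{L^8_t}+\|\tilde U-W\|_{L^\infty\cH^1}\leq h^{-\eps},\qquad\|R(T)\|_1\leq h^{1/2},\\
\|\tilde e\|_{L^2L^2}\leq h^{1-\eps},\qquad\|\tilde e\|_{L^2\cH^{1/2}}\leq h^{1/4-\eps}.
\end{gathered}
\end{equation}
We fix such a realization.

\emph{Step 4: the exact solution.} We look for a fixed point of
$$
\mathcal Tz(t)=-i\int_0^te^{(t-t')L}\big[F(\tilde U+z)-F(\tilde U)+\tilde e\big]dt'.
$$
Let $k(t)=(1+\|\tilde U(t)\|_{L^{24}})^8$, and for a large constant $\Gamma$ put
$$
\|z\|_*=\sup_t\,e^{-\Gamma\int_0^tk}\|z(t)\|.
$$
By \eqref{good}, this norm is equivalent to that of $L^\infty L^2$ uniformly in $h$. The set
$$
\mathcal B=\left\{z:\ \|z\|_{L^\infty\cH^1}+\|z\|_{L^4L^\infty}\leq h^{1/8},\ \|z\|_*\leq h^{1-2\eps}\right\}
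$$
is complete for it.

If $z_1,z_2\in\mathcal B$ and $w=z_1-z_2$, then
$$
|F(\tilde U+z_1)-F(\tilde U+z_2)|\lesssim|\tilde U|^{p-1}|w|+(|z_1|+|z_2|)^{p-1}|w|.
$$
The first term has norm $\lesssim k^{1/2}\|w\|$ in $L^{3/2}\subset\cH^{-1/2}$, and we put the second in $L^1L^2$. Applying \eqref{kato} with $s=0$ on $[0,t]$, we get
$$
\|\mathcal Tz_1-\mathcal Tz_2\|_*\lesssim(\Gamma^{-1/2}+h^{1/4})\|w\|_*.
$$
Fix $\Gamma$ so that the Lipschitz constant is at most $1/2$ for small $h$. Since $\|\mathcal T0\|_*\lesssim h^{1-\eps}$, the map $\mathcal T$ preserves the second condition in $\mathcal B$.

For the first condition, let $H=F(\tilde U+z)-F(\tilde U)-F(z)$. Then
$$
|H|\lesssim|\tilde U||z|(|\tilde U|+|z|)^{p-2},\qquad|\nabla H|\lesssim(|\tilde U||\nabla z|+|\nabla\tilde U||z|)(|\tilde U|+|z|)^{p-2}.
$$
Write $n(t)=\|z(t)\|_{L^\infty}$. Putting $\nabla W$ in $L^\infty$ and $\nabla(\tilde U-W)$ in $L^2$, we find
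$$
h^{-1}\|H(t)\|+\|H(t)\|_1\lesssim h^{-2\eps}(m+n)^4.
$$
On the set of times where $n\leq1$, interpolation gives $\|H\|_{L^2\cH^{1/2}}\lesssim h^{1/2-6\eps}$. The remaining set has measure at most $\int n^4\leq h^{1/2}$, so on it the Cauchy--Schwarz inequality gives $\|H\|_{L^1\cH^1}\lesssim h^{1/4-6\eps}$. Finally, $\|F(z)\|_{L^1\cH^1}\lesssim h^{p/8}$. By \eqref{good} and Lemma \ref{linear},
$$
\|\mathcal Tz\|_{X_T}+\|\mathcal Tz\|_{L^2\cH^{3/2}}\lesssim h^{1/4-6\eps}=o(h^{1/8}).
$$
Thus $\mathcal T$ has a fixed point $z\in\mathcal B\cap X_T$. By \eqref{feedback} and \eqref{approx}, $u=\tilde U+z$ is a controlled trajectory with force $g_0-ia\Lambda a(R+z)$. It starts at $v(0)$, and $u(T)-v(T)=R(T)+z(T)$ tends to zero in $\cH^1$ with $h$.
\end{proof}

\subsection{From variances to phases}
The remaining limits are taken in $\cH^2$, using the following consequence of Gronwall's inequality.

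\begin{itemize}
\item[(C)] Let $S_n(t)$ be groups on $\cH^2$ which, uniformly for $0\leq t\leq T$, are bounded and converge strongly to a group $S_\infty(t)$. Let $G_n:[0,T]\times\cH^2\to\cH^2$ be continuous maps which, on bounded sets, are uniformly Lipschitz in the second variable and converge uniformly to $G_\infty$. Consider
$$
v(t)=S_n(t)u+\int_0^tS_n(t-t')G_n(t',v(t'))\,dt'.
$$
If this equation has a solution in $C([0,T];\cH^2)$ for $n=\infty$, then it has one for large $n$, and these solutions converge to it.
\end{itemize}

For example, let $V$ be smooth and real, and rescale time by $\tau$. Then (C) shows that for small $\tau$ the solution of
\begin{equation}\label{kick}
(i\partial_t+\Delta)v=F(v)+\tau^{-1}Vv,\qquad v(0)=u\in\cH^2,
\end{equation}
exists on $[0,\tau]$, and that $v(\tau)$ tends to $e^{-iV}u$ in $\cH^2$ as $\tau\to0$.

Let $\cC$ be the set of real $V\in C^\infty(M)$ such that $u\to_0e^{-i\mu\lambda V}u$ for all $u\in\cH^2$ and $\lambda\geq0$. It is a convex cone. We have to show that it contains every smooth real function.

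\begin{lemma}\label{cone}
{\rm(a)} The cone $\cC$ contains the real constants, the real functions in $C_c^\infty(\omega)$, and the functions $\langle\sigma^{(p-1)/2}\rangle$ with $\sigma$ as in \eqref{Ksigma}.

{\rm(b)} If $V\in\cC$ and $v\in C([0,T];\cH^2)$ solves $(i\partial_t+\Delta)v=F(v)+\mu Vv$, then $v(0)\to_Tv(T)$.

{\rm(c)} If $V_n\in\cC$ are uniformly bounded and converge almost everywhere to $V\in C^\infty(M)$, then $V\in\cC$.
\end{lemma}

\begin{proof}
(a) If $V$ is supported in $\omega$, the last term in \eqref{kick} is itself an admissible force, so $V\in\cC$.

Next, $\mathcal F(\nu,v)=\nu^p\mathcal F(1,v/\nu)$. The function $\mathcal F(1,\cdot)$ is smooth and odd, and its differential at zero is multiplication by $\mu c_p$, where $c_p=\frac{p+1}2\E|Z|^{p-1}$. Therefore, for bounded $v$,
$$
\mathcal F(\nu,v)=\mu c_p\nu^{p-1}v+O\big((1+\nu)^{p-3}\big).
$$
The remainder obeys the same bound after up to three derivatives in $v$, $\bar v$ and $\log\nu$. Fix $\lambda>0$ and $0\leq\vartheta\in C_c^\infty((0,1))$ with $c_p\int\vartheta^{p-1}=1$. In \eqref{averaged} take $T=\tau=\lambda A^{1-p}$ and $\alpha(t)=A\vartheta(t/\tau)$. After rescaling time to $[0,1]$, the equation becomes
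$$
(i\partial_t+\tau\Delta)v=\mu\lambda c_p\vartheta(t)^{p-1}\langle\sigma^{(p-1)/2}\rangle v+O(A^{-2}),
$$
where the error is measured in the Lipschitz norm on bounded subsets of $\cH^2$. Let $A\to\infty$. By (C) and Proposition \ref{averaging}, $\langle\sigma^{(p-1)/2}\rangle\in\cC$. The choice $b=0$ gives $1\in\cC$, and then $-1\in\cC$ by the periodicity of $e^{i\lambda}$.

(b) Alternate the unforced flow for time $\delta=T/n$ with multiplication by $e^{-i\mu\delta V}$. On bounded subsets of $\cH^2$, one such step has Lipschitz constant $1+O(\delta)$. Along the compact orbit of $v$, Duhamel's formula shows that it differs from the exact flow by $o(\delta)$. Hence the result of $n$ steps tends to $v(T)$.

(c) Fix $u\in\cH^2$, $\lambda\geq0$ and a small $\tau$. Let $H_n=-\Delta+\mu\lambda\tau^{-1}V_n$, and define $H$ in the same way from $V$. The graph norms of the $H_n$ are uniformly equivalent to that of $\cH^2$, and $H_n\phi\to H\phi$ in $L^2$ for $\phi\in\cH^2$. So $e^{-itH_n}\to e^{-itH}$ strongly in $L^2$. Since $H_n$ commutes with its group, the convergence also holds strongly in $\cH^2$. By (C) and (b), $u\to_\tau v(\tau)$, where $v$ solves \eqref{kick} with $\mu\lambda V$ in place of $V$. Now let $\tau\to0$.
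\end{proof}

\begin{proof}[Proof of Theorem \ref{phases}]
Fix a good covector $(x_0,\xi_0)$, and let $\gamma=(p-1)/2>1$. Given a real $\beta\in C_c^\infty(\cO)$ and a small $\delta\in\R$, take $b=(b_0^2+\delta\beta)^{1/2}-b_0$ in \eqref{Ksigma}. Then $\sigma=1+\delta\rho_\beta$ when $\chi(s)=1$. For the other $s\in J$, both $\sigma-1$ and $\rho_\beta$ are supported in $\supp\tilde a$. By Lemma \ref{cone}(a),
$$
\delta^{-2}\int_J\big[(1+\delta\rho_\beta)^\gamma+(1-\delta\rho_\beta)^\gamma-2\big]ds\in\cC.
$$
Let $\delta\to0$. Since $\gamma(\gamma-1)>0$, Lemma \ref{cone}(c) gives $\int_J\rho_\beta^2\,ds\in\cC$. Treating real and imaginary parts separately, we conclude that
\begin{equation}\label{squares}
\int_J|\rho_\beta(s,\cdot)|^2ds\in\cC\qquad\text{for every complex }\beta\in C_c^\infty(\cO).
\end{equation}

We localize these functions by phase mixing. Choose $0\leq\beta_0\in C_c^\infty(\cO)$ with $\beta_0(x_0,\xi_0)>0$ and small support. Choose a real $\theta\in C^\infty(M)$ with $\xi\cdot d\theta(x)>0$ on $\supp\beta_0$. For a real $\psi\in C^\infty(M)$ put $\beta_n=\psi\beta_0e^{in\theta}$.

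In the integral defining $\rho_{\beta_n}$, write $\xi=r\xi'$ with $|\xi'|=1$. The base point of $\Phi_{-s}(x,r\xi')$ is $\ell(-2rs)$, where $\ell$ is the unit speed billiard trajectory through $(x,\xi')$. On the support of the integrand, the phase $\theta(\ell(-2rs))$ has first $r$-derivative comparable to $|s|$ in size, and second $r$-derivative $O(s^2)$. One integration by parts in $r$ gives
$$
|\rho_{\beta_n}(s,x)|\lesssim(1+n|s|)^{-1},\qquad s\in J,\ x\in M.
$$
On the other hand, for fixed $s$ and $x\in M^\circ$,
$$
e^{-in\theta(x)}\rho_{\beta_n}(s/n,x)\longrightarrow\psi(x)I(s,x),\qquad I(s,x)=(2\pi)^{-3}\int\beta_0(x,\xi)e^{-2is\,\xi\cdot d\theta(x)}d\xi.
$$
By dominated convergence, $n\int_J|\rho_{\beta_n}|^2ds$ converges boundedly on $M^\circ$ to $\psi^2w$, where $w=\int_\R|I(s,\cdot)|^2ds$. The function $w$ is smooth, because $d\theta\neq0$ over the support of $\beta_0$, and it is positive near $x_0$. By \eqref{squares} and Lemma \ref{cone}(c), $\psi^2w\in\cC$.

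It follows that each $x_0\in M_0$ has a neighborhood such that $\cC$ contains the square of every smooth real function supported there. Take a locally finite partition $\sum_j\psi_j^2=1$ on $M_0$ subordinate to these neighborhoods. If $V\in C^\infty(M)$ is positive, the partial sums of $\sum_j(\psi_j\sqrt V)^2$ lie in $\cC$ and converge boundedly to $V$ on $M_0$. Since $M_0$ has full measure, $V\in\cC$. Adding constants, we see that $\cC$ contains every smooth real function.
\end{proof}

\section{Exact Controllability}\label{sec control}

We first use Theorem \ref{phases} to bring a state close to zero, by carrying pieces of it into $\omega$ and erasing them there. A local argument then takes it exactly to zero.

\subsection{Transport and erasure}
Gradient flows can be produced by conjugating the equation with a large phase. We take this device from Beauchard and Pozzoli \cite{BP}; see \cite{BCP,Tor} for nonlinear equations.

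\begin{proposition}\label{erase}
We have $u\to_00$ for every $u\in\cH^2$.
\end{proposition}

\begin{proof}
For a real $\varphi\in C_c^\infty(M^\circ)$, let $A_\varphi=2\nabla\varphi\cdot\nabla+(\Delta\varphi)$. The function $v(t)=e^{i\varphi/\tau}w(t/\tau)$ solves
$$
(i\partial_t+\Delta)v=F(v)-\tau^{-2}|\nabla\varphi|^2v
$$
exactly when
$$
\partial_tw=(i\tau\Delta-A_\varphi)w-i\tau F(w).
$$
The operator $i\tau\Delta-A_\varphi$ is skew-adjoint on $L^2$, with domain $\cH^2$. Conjugating it by $\Lambda^2$ adds the bounded operator $[\Delta,A_\varphi]\Lambda^{-2}$, so its group is bounded on $\cH^2$ uniformly in $\tau$. The group converges strongly to $e^{-tA_\varphi}$ as $\tau\to0$. Indeed, $e^{-tA_\varphi}$ is the identity near $\partial M$ and preserves $\cH^4$, and for data in $\cH^4$ the convergence follows from Duhamel's formula. By (C), Theorem \ref{phases} and Lemma \ref{cone}(b),
\begin{equation}\label{transport}
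u\to_0e^{-A_\varphi}u\qquad\text{for all }u\in\cH^2.
\end{equation}
The operator $e^{-A_\varphi}$ pushes half-densities forward by the time-one flow of $2\nabla\varphi$. Its inverse is obtained by replacing $\varphi$ with $-\varphi$.

For $\psi\in C_c^\infty(\omega\cap M^\circ)$, apply the constant force $-i\tau^{-1}\psi u$ for a time $\tau$ and use (C). This gives
\begin{equation}\label{cut}
u\to_0(1-\psi)u\qquad\text{for all }u\in\cH^2.
\end{equation}
Gradients span every tangent space. The group generated by the above flows therefore has open orbits, and so it acts transitively on the connected manifold $M^\circ$. Given $x\in M^\circ$, some element of the group maps a neighborhood of $x$ into $\omega$. Apply it by \eqref{transport}, cut off by \eqref{cut}, and apply its inverse. This proves \eqref{cut} for all $\psi$ supported near $x$.

Let now $\psi\in C_c^\infty(M^\circ)$ with $0\leq\psi<1$. A partition of unity applied to $\log(1-\psi)$ writes $1-\psi$ as a finite product of factors already treated, so \eqref{cut} holds for $\psi$. By taking limits it holds when $0\leq\psi\leq1$.

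If $\partial M$ is empty, take $\psi=1$. Otherwise take $\psi_n$ equal to $1$ on $\{d\geq2/n\}$ with $|\nabla\psi_n|\lesssim n$. Then
$$
\|(1-\psi_n)u\|_1\lesssim\big\||\nabla u|+|u|/d\big\|_{L^2(d\leq2/n)},
$$
which tends to zero by Hardy's inequality.
\end{proof}

\subsection{Small data}
The following lemma is proved by the usual duality and fixed point argument (cf.\ \cite{La2}).

\begin{lemma}\label{local}
For every $T>0$, each sufficiently small $u_0\in\cH^2$ is joined to zero by a controlled trajectory of duration $T$.
\end{lemma}

\begin{proof}
The operator $\Lambda^{-2}a\Lambda^2-a$ is compact on $L^2$, since its adjoint is $-[\Delta,a]\Lambda^{-2}$. Applying \eqref{obs} to $\Lambda^{-2}\phi$, we get
\begin{equation}\label{obs2}
\|\phi\|_{-2}^2\lesssim_T\int_0^T\|ae^{it\Delta}\phi\|_{-2}^2\,dt
\end{equation}
up to a compact remainder. The remainder can be dropped provided that the right side vanishes only for $\phi=0$. Suppose it vanishes. Mollifying $e^{it\Delta}\phi$ in time gives $L^2$ solutions that are annihilated by $a$ on $[T/3,2T/3]$. They are zero by \eqref{obs}, so $\phi=0$.

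By \eqref{obs2} and duality there is a bounded linear map $\mathcal G:\cH^2\to L^2([0,T];\cH^2)$ with $\int_0^Te^{-it\Delta}a\,\mathcal Gw\,dt=w$. Consider the equation
$$
u(t)=e^{it\Delta}\Big(u_0-i\int_0^te^{-it'\Delta}\big(F(u)+a\,\mathcal Gw\big)dt'\Big),\qquad w=-iu_0-\int_0^Te^{-it\Delta}F(u)\,dt.
$$
For small $u_0$ the right side is a contraction on a small ball of $C([0,T];\cH^2)$. Its fixed point solves \eqref{NLS} with $g=a\,\mathcal Gw$, and $u(T)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We join $u_0$ to zero in four stages, each of duration at most $T/8$. First, Lemma \ref{nonlinear}(ii) takes $u_0$ to a state in $\cH^2$. Second, Proposition \ref{erase} takes that state to one that is as small as we like in $\cH^1$. Third, Lemma \ref{nonlinear}(ii) takes this to a state that is as small as we like in $\cH^2$. Fourth, Lemma \ref{local} takes it to zero. The solution then rests at zero until time $T/2$.

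In the same way we find a controlled trajectory $w$ on $[0,T/2]$ joining $\overline{u_1}$ to zero. Then $\overline{w(T-t)}$ is a controlled trajectory on $[T/2,T]$ joining zero to $u_1$. Concatenating the two proves existence. Uniqueness in $X_T$ was noted in the introduction.
\end{proof}

\section{Further Results and Remarks}\label{sec further}

\subsection{Boundary control}
Let $\Omega\subset M^\circ$ be a smooth domain such that $\omega=M\setminus\overline\Omega$ satisfies (GCC). Extend $u_0,u_1\in H^1_0(\Omega)$ by zero, apply Theorem \ref{main}, and restrict to $\Omega$. For any $T>0$ this gives a solution
$$
u\in C([0,T];H^1(\Omega))\cap L^4([0,T];L^\infty(\Omega))
$$
of the unforced equation that joins $u_0$ to $u_1$ and vanishes on $\partial\Omega\cap\partial M$. Its trace on the rest of $\partial\Omega$ is a Dirichlet control. Taking $M$ to be a large ball, we see that every smooth bounded domain in $\R^3$ can be controlled from its whole boundary.

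\subsection{What is not covered}
The cubic equation is not covered. When $p=3$ the averaged potential is linear in the variance, so the second difference leading to \eqref{squares} vanishes. We give no estimate for the size of the force, which is obtained by several successive limits. Finally, we do not know whether Theorem \ref{main} holds with forces in $L^2([0,T];H^1_0)$. The damping in \eqref{feedback} does not belong to that class, and our construction of finite energy solutions depends on it.

\end{document}
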